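\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\G}{\Gamma}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\ff}{\mathbf f}
\newcommand{\kk}{\mathbf k}
\newcommand{\fr}{\mathfrak}

\begin{document}

\title{Negatively curved ends and simplicial volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a closed $3$-manifold is the cross-section of an end of a complete finite volume $4$-manifold of bounded negative curvature if and only if it is aspherical and has zero simplicial volume. The same criterion holds for aspherical locally homogeneous manifolds of any dimension. We also construct negatively curved cusps whose cross-sections are arbitrary iterated circle bundles over nonpositively curved manifolds, or irreducible higher dimensional graph manifolds. By contrast, in each dimension $\ge 4$ we exhibit a closed aspherical manifold of zero simplicial volume that is not a cross-section of an end.
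\end{abstract}

\maketitle

\section{Introduction}

Suppose that an open manifold $V$ carries a complete Riemannian metric of finite volume whose sectional curvature $K$ takes values in $[-1,0)$. By work of Gromov and Schroeder~\cite{Gro78, BGS} it is the interior of a compact manifold $\overline V$. We call a closed manifold an \emph{end} if it is a component of the boundary of some such $\overline V$.

An end has zero simplicial volume~\cite[p.~37]{Gro82}. An end of dimension $\le 4$ is aspherical~\cite[Corollary 5]{AP}; in dimension three this is due to Nguyen Phan, see~\cite{Avr}. Which aspherical manifolds are ends is an open problem discussed in~\cite{Bel, FS}. The simplest conceivable answer is that all those of zero simplicial volume are. We prove this in dimension three and disprove it in every higher dimension.

Early examples of ends were certain graph manifolds~\cite{AS} and certain circle bundles over hyperbolic manifolds~\cite{Fuj}. The later ones come from the following result of Ontaneda~\cite{Ont}, which we quote in the form given in~\cite[Theorem 1.1]{Bel}. A manifold \emph{bounds} if it is the whole boundary of a compact connected manifold.

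\begin{thm}[Ontaneda]\label{thm:ont}
Let $B$ be a closed $n$-manifold, possibly disconnected, that bounds. Assume that
\begin{enumerate}
\item[(i)] $n\le 4$, or every h-cobordism on $B$ is a product;
\item[(ii)] $\R\times B$ has a complete metric of bounded negative sectional curvature that gives $(-\infty,0]\times B$ finite volume and has the form $dr^2+e^{2r}g_B$ for large $r$.
\end{enumerate}
Then $B=\partial\overline V$, where $V$ is connected and has a complete finite volume metric with $-1\le K<0$.
\end{thm}

As in~\cite{FS}, we allow any lower curvature bound in (ii), since $V$ can be rescaled. Because $B\sqcup B$ bounds, a connected manifold satisfying (i) and (ii) is an end.

Condition (ii) was verified for infranilmanifolds in~\cite{BK} and for $3$-dimensional $Sol$ manifolds in~\cite{Pha}. Belegradek~\cite{Bel} verified it for a class $\mathcal B$ generated by infranilmanifolds, some special circle bundles over complex hyperbolic manifolds, and closed manifolds of $K\le0$ with a local Euclidean de Rham factor. The permitted operations are products, disjoint unions, and products with closed manifolds of $K\le 0$. Fujiwara and Shioya~\cite{FS} added graph manifolds whose pieces are glued by isometries. These admit metrics of $K\le 0$, which many graph manifolds do not~\cite{Lee}. Our construction gives the following.

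\begin{thm}\label{thm:main}
Condition \textup{(ii)} holds for every irreducible graph manifold, as defined in Section~\textup{\ref{sec:graph}}, and for every manifold in the class $\mathcal T$ of Section~\textup{\ref{sec:towers}}. The class $\mathcal T$
\begin{itemize}
\item contains every closed aspherical locally homogeneous manifold that has no locally symmetric metric of noncompact type, and every closed manifold of $K\le 0$ with a local Euclidean de Rham factor;
\item contains every circle bundle whose base lies in $\mathcal T$ or is a closed manifold of $K\le 0$;
\item is closed under products, disjoint unions, and products with closed manifolds of $K\le 0$.
\end{itemize}
\end{thm}

In particular $\mathcal T$ contains $\mathcal B$ and all infrasolvmanifolds. Our graph manifolds may have any dimension and arbitrary affine gluings. Irreducibility means that the fibers of adjacent pieces share no tangent direction. (In dimensions $\ge4$ the isometric gluings of~\cite{FS} need not be irreducible, so there neither result contains the other.) Theorem~\ref{thm:main} leads to a complete list of $3$-dimensional ends.

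\begin{thm}\label{thm:three}
A closed $3$-manifold, not necessarily connected or orientable, is the boundary of a compact connected manifold whose interior has a complete finite volume metric with $-1\le K<0$ if and only if each of its components is aspherical and has zero simplicial volume.
\end{thm}

\begin{cor}\label{cor:hom}
A closed aspherical locally homogeneous manifold is an end if and only if it has zero simplicial volume.
\end{cor}

For general aspherical manifolds, dimension three is the limit.

\begin{thm}\label{thm:no}
\textup{(1)} For each $n\ge 4$ there is a closed aspherical $n$-manifold that bounds, has zero simplicial volume, and is not an end.

\textup{(2)} There is a $3$-dimensional graph manifold $M$ such that $M\times T^k$ violates \textup{(ii)} for all $k\ge1$, and is not an end for $k\ge 3$.
\end{thm}

The manifolds in (1) are bundles over tori whose fiber is a genus two surface. Part (2) shows that irreducibility cannot be dropped from Theorem~\ref{thm:main}. Moreover, $M=\partial\overline V$ by Theorem~\ref{thm:three}, so $M\times T^k$ is the boundary of $\overline V\times T^k$, whose interior has finite volume and $-1\le K\le 0$. Thus bounded negative and bounded nonpositive curvature allow different ends, a point left open in~\cite{Avr}. We do not have a characterization of all ends of dimension $\ge 4$.

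Two ideas underlie Theorem~\ref{thm:main}. A conformal change reduces (ii) to building a cusp with convex boundary, and it absorbs exponentially small positive curvature. The twisting of fibers contributes only such small errors if the fibers shrink fast enough. Suppressing the curvature of a connection by shrinking fibers is a familiar device, cf.~\cite{And, Fuj}, and different rates of shrinking along a nilpotent filtration were used in~\cite{BK}. Our model for the junction of two pieces of a graph manifold is inspired by the complement of two orthogonal planes in $\mathbf H^4$, which was studied in~\cite{AS}.

\section{Curvature formulas}\label{sec:formulas}

We abbreviate $\langle R(a,b)c,d\rangle$ to $(a,b,c,d)$, with the sign convention that $(a,b,b,a)$ is the sectional curvature when $a,b$ are orthonormal.

\subsection*{Conformal changes} Let $g=dr^2+g_r$ with $\partial_rg_r\ge0$, so that $\Hess r\ge 0$. Let $\phi$ be a nondecreasing function of $r$. On a $2$-plane $\Pi$ making angle $\vartheta$ with $\partial_r$ we have
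\begin{equation}\label{eq:conf}
\begin{aligned}
e^{2\phi}K_{e^{2\phi}g}&=K_g-\phi''\cos^2\vartheta-(\phi')^2\sin^2\vartheta-\phi'\operatorname{tr}_\Pi\Hess r\\
&\le K_g-\min\{\phi'',(\phi')^2\}.
\end{aligned}
\end{equation}

\subsection*{Warped products} Let $g=g_0+\sum f_i^2g_i$ on $M_0\times\prod M_i$, where the $f_i$ are positive functions on $M_0$. By the formulas of~\cite{BO}, the curvature operator preserves the summands $\Lambda^2TM_0$, $TM_0\otimes TM_i$, $TM_i\otimes TM_j$, $\Lambda^2TM_i$. The corresponding curvatures are
\begin{equation}\label{eq:warp}
K_{g_0},\qquad -\frac{\Hess f_i}{f_i},\qquad -\frac{\langle\nabla f_i,\nabla f_j\rangle}{f_if_j},\qquad \frac{K_{g_i}-|\nabla f_i|^2}{f_i^2},
\end{equation}
where the Hessian is evaluated on unit vectors. A decomposable bivector has decomposable components in $\Lambda^2TM_0$ and $\Lambda^2TM_i$. Hence every sectional curvature of $g$ lies between the infimum and the supremum of the quantities~\eqref{eq:warp}.

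\subsection*{Comparison of frames} Let $\{e_a\}$ be a local frame with $[e_a,e_b]=\sum c_{ab}^de_d$. By Koszul's formula, the components of the curvature tensor are universal polynomials in the following data: the metric coefficients $g_{ab}$, $g^{ab}$, their first and second derivatives along the frame, the $c_{ab}^d$, and their first derivatives along the frame. So if the data of two framed metrics are uniformly bounded and differ by $O(\delta)$, then their curvature components differ by $O(\delta)$.

\subsection*{Flat fibers} Let $\mathcal P(E)$ be the space of inner products on a real vector space $E$. For a map $Q\colon Z\to\mathcal P(E)$ and a vector $\xi$ tangent to $Z$, put $A_\xi=\frac12Q^{-1}\partial_\xi Q$. This is a $Q$-symmetric endomorphism of $E$. With the metric $\|A\|^2=\operatorname{tr}A^2$, the space $\mathcal P(E)$ is symmetric and $(A,A',A',A)=-\|[A,A']\|^2$. The map $Q$ is totally geodesic if and only if $A_{\dot c}$ is constant along every geodesic $c$ of $Z$.

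\begin{lem}
Suppose that $Q$ is totally geodesic. Give $Z\times E$ the metric $g_Z+Q$, and write $A_a=A_{e_a}$ for an orthonormal basis $\{e_a\}$ tangent to $Z$. Then for $\xi,\eta$ tangent to $Z$ and $v,w\in E$,
\begin{equation}\label{eq:flat}
\begin{aligned}
(\xi+v,\eta+w,\eta+w,\xi+v)={}&(\xi,\eta,\eta,\xi)_Z-|A_\xi w-A_\eta v|^2-2\langle[A_\xi,A_\eta]w,v\rangle\\
&-\sum_a\big(\langle A_av,v\rangle\langle A_aw,w\rangle-\langle A_av,w\rangle^2\big).
\end{aligned}
\end{equation}
\end{lem}

\begin{proof}
Extend $v,w$ to constant fields, and $\xi,\eta$ to fields on $Z$ that are parallel at the given point. The slices $Z\times\{v\}$ are totally geodesic, and
\[
\nabla_\xi v=\nabla_v\xi=A_\xi v,\qquad \nabla_vw=-\sum_a\langle A_av,w\rangle e_a.
\]
Since $Q$ is totally geodesic, $\partial_\xi A_\eta+\partial_\eta A_\xi=0$. The Maurer--Cartan equation gives $\partial_\xi A_\eta-\partial_\eta A_\xi=-2[A_\xi,A_\eta]$. Hence $\partial_\xi A_\eta=-[A_\xi,A_\eta]$, and so
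\[
R(\xi,\eta)v=-[A_\xi,A_\eta]v,\qquad R(\xi,v)\eta=A_\eta A_\xi v.
\]
The Gauss equation identifies $(v,w,w,v)$ with the second line of~\eqref{eq:flat}. Components with an odd number of entries in $E$ vanish, because translations of $E$ and $v\mapsto -v$ are isometries. Expanding the left hand side now gives~\eqref{eq:flat}.
\end{proof}

\section{Convex boundaries}

Conformal changes were used to extend metrics past a convex boundary by Pigola and Veronelli~\cite{PV}; see also~\cite{WZ}. We need the following variant.

\begin{lem}\label{lem:convex}
Let $B$ be closed. If $(-\infty,0]\times B$ has a complete metric $g$ of finite volume and bounded negative curvature with strictly convex boundary, then $B$ satisfies \textup{(ii)}.
\end{lem}

\begin{proof}
Extend $g$ slightly past the boundary, and let $r$ be the signed distance to the boundary. For some $\delta<\frac12$ we have $g=dr^2+g_r$, $\partial_rg_r>0$ and $K<0$ when $|r|\le2\delta$. Choose a metric $g_B$ that exceeds $g_{2\delta}$, and a nondecreasing function $\chi$ equal to $0$ for $r\le\delta$ and to $1$ for $r\ge2\delta$. Replace $g_r$ by $(1-\chi)g_r+\chi e^{2r}g_B$. This family is defined for all $r\ge0$ and still satisfies $\partial_r g_r>0$.

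Let $\phi(r)$ be convex, zero for $r\le0$, and such that $\phi''$ and $(\phi')^2$ exceed all sectional curvatures of the new metric $g$ for $r\in[\delta,1]$. By~\eqref{eq:conf}, $e^{2\phi}g$ has $K<0$ for $r\le1$. Near $r=1$ it has the form $d\rho^2+f(\rho)^2g_B$ with $f'>0$. By~\eqref{eq:warp}, negativity of the curvature says that $f''>0$ and $(f')^2>K_{g_B}$. Continue $f$ so that $f''>0$ and $f$ is eventually a multiple of $e^\rho$. Both inequalities persist, and $K\to-1$ as $\rho\to\infty$.
\end{proof}

\begin{lem}\label{lem:error}
Let $B$ be closed, and let $g=dr^2+g_r$ be a finite volume metric on $(-\infty,0]\times B$. If $0\le\Hess r\le C$ and $-C\le K\le Ce^r$ for a constant $C$, then $B$ satisfies \textup{(ii)}.
\end{lem}

\begin{proof}
Take $\phi=\Lambda e^{r/2}$ with $\Lambda>\max\{1,4C\}$. Then $\phi''$ and $(\phi')^2$ exceed $Ce^r$. By~\eqref{eq:conf}, $e^{2\phi}g$ has bounded negative curvature. It is complete and has finite volume because $\phi$ is bounded, and its boundary is strictly convex because $\phi'>0$. Apply Lemma~\ref{lem:convex}.
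\end{proof}

\section{Towers}\label{sec:towers}

A \emph{tower} is a sequence $Y_m\to\dots\to Y_1\to Y_0=X$ in which $X$ is a Hadamard manifold (possibly a point), and each $Y_i\to Y_{i-1}$ is a principal bundle with a connection, whose structure group is a real vector space $E_i$. In addition, a group $\G$ acts on all the $Y_i$, compatibly with the projections, so that
\begin{itemize}
\item $\G$ acts on $X$ by isometries, and on $Y_m$ freely, properly and cocompactly;
\item $\G$ preserves the connections, and $\gamma(y+v)=\gamma y+\rho_i(\gamma)v$ for $y\in Y_i$ and $v\in E_i$, where $\rho_i\colon\G\to GL(E_i)$ is a representation;
\item for each $i$ there is a $\rho_i$-equivariant totally geodesic map $q_i\colon X\to\mathcal P(E_i)$.
\end{itemize}
If $\rho_i$ preserves an inner product, then $q_i$ may be taken constant. Put $E=\bigoplus E_i$. We define $\mathcal T$ to be the class of closed manifolds each of whose components is $Y_m/\G$ for a tower with $E\ne0$.

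\begin{prop}\label{prop:closed}
The class $\mathcal T$ contains the closed manifolds of $K\le0$ with a local Euclidean de Rham factor, and has the last two properties listed in Theorem~\textup{\ref{thm:main}}.
\end{prop}

\begin{proof}
A de Rham splitting $\R^s\times X$, with $\R^s$ the whole Euclidean factor, is a tower with $m=1$ and $\rho_1$ orthogonal. Any closed manifold of $K\le0$ comes from a tower with $m=0$. After padding with zero vector spaces, the levelwise product of two towers is a tower. This settles the statements about products.

A circle bundle $B'$ over $Y_m/\G$ has structure group $O(2)$; choose an $O(2)$-connection. Since $Y_m$ is contractible, the universal cover $Y_{m+1}$ of $B'$ is a principal $\R$-bundle with a connection over $Y_m$. Then $\pi_1(B')$ acts on the extended tower, and $\rho_{m+1}$ takes values in $\{\pm1\}$.
\end{proof}

\begin{thm}\label{thm:tower}
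Every manifold in $\mathcal T$ satisfies \textup{(ii)}.
\end{thm}

\begin{proof}
We may assume $B=Y_m/\G$. Put $q=\bigoplus q_i\colon X\to\mathcal P(E)$. The graph of $q$ is totally geodesic in $X\times\mathcal P(E)$. Replace the metric of $X$ by $1+\dim X$ times the metric induced on the graph, and call the result $g_X$. It is $\G$-invariant and has the same geodesics as before. For $\xi,\eta$ tangent to $X$ and a $g_X$-orthonormal basis $\{e_a\}$ we now have
\begin{equation}\label{eq:base}
(\xi,\eta,\eta,\xi)_X\le-\|[A_\xi,A_\eta]\|^2,\qquad \sum_a\|A_{e_a}\|^2\le1.
\end{equation}
Set $\lambda_0=0$ and $\lambda_i=4^i$ for $i\ge1$. The connections identify $TY_m$ with the pullback of $TX\oplus E_1\oplus\dots\oplus E_m$, so
\[
g=dr^2+g_X+\sum_{i=1}^me^{2\lambda_ir}q_i
\]
is a $\G$-invariant metric on $(-\infty,0]\times Y_m$. The eigenvalues of $\Hess r$ are among the $\lambda_i$. The quotient has finite volume since $E\ne0$. By Lemma~\ref{lem:error} it remains to show that $-C\le K\le Ce^r$.

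\emph{The model.} Let $g^0$ be the metric given by the same formula on $\R\times X\times E$. It has the form $g_Z+Q$, where $Z=\R\times X$ and $Q=\bigoplus e^{2\lambda_ir}q_i$. The endomorphism $A_{\partial_r}$ acts as the scalar $\lambda_i$ on $E_i$. Hence $Q$ is totally geodesic and $A_{\partial_r}$ commutes with every $A_\xi$. So the first inequality of~\eqref{eq:base} holds on $Z$ as well.

In the sum in~\eqref{eq:flat}, the term for $\partial_r$ is at least $16|v\wedge w|^2$. By~\eqref{eq:base} the remaining terms have total absolute value at most $|v\wedge w|^2$. Put $\kappa=\|[A_\xi,A_\eta]\|$. As $[A_\xi,A_\eta]$ is skew, \eqref{eq:flat} is at most
\[
-\kappa^2+2\kappa|v\wedge w|-15|v\wedge w|^2\le0.
\]
Thus $K_{g^0}\le0$.

\emph{The error.} Take local coordinate fields on $X$, which we say have level $0$. Take bases of the $E_i$, viewed as vertical fields on $Y_i$, which have level $i$. Lift all these fields horizontally to $Y_m$. Two fields of levels $i\le j$ are lifts of commuting fields on $Y_j$, so their bracket involves only fields of levels $k>j$. The coefficient of a field of level $k$ can be computed on $Y_k$, where it is $E_k$-invariant. It is therefore a function on $Y_{k-1}$.

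Multiply each field of level $i$ by $e^{-\lambda_ir}$, and add $\partial_r$ to the frame. The coefficient above is multiplied by $e^{(\lambda_k-\lambda_i-\lambda_j)r}$. Its derivative along a new frame field of level $l$ vanishes if $l\ge k$, and otherwise acquires a further factor $e^{-\lambda_lr}$. Since $\lambda_k-3\lambda_{k-1}\ge1$, all these coefficients and their frame derivatives are $O(e^r)$.

In the analogous frame for $g^0$ these coefficients vanish. The brackets with $\partial_r$ are the same in the two frames and have constant coefficients. The metric coefficients are the same functions on $X$. Comparison of frames shows that the curvature tensors are bounded and differ by $O(e^r)$ for $r\le 0$, uniformly over compact subsets of $Y_m$. As $\G$ is cocompact, the theorem follows.
\end{proof}

\section{Locally homogeneous manifolds}

\begin{prop}\label{prop:hom}
A closed aspherical manifold $B$ with homogeneous Riemannian universal cover either lies in $\mathcal T$ or has a locally symmetric metric of noncompact type.
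\end{prop}

\begin{proof}
Write the universal cover as $Y=G/C$, where $G$ is the full isometry group. It has finitely many components, and $C$ is a maximal compact subgroup because $Y$ is contractible. So every compact normal subgroup of $G$ lies in $C$, and hence is trivial. In particular the nilradical $N$ of the identity component $G^0$ contains no torus. Thus $N$ is simply connected and acts freely and properly on $Y$.

Refine the lower central series of $N$ to a series of closed connected normal subgroups $N_j$ of $G$ whose successive quotients are irreducible $G$-modules. The manifolds $Y/N_j$ form a sequence of principal bundles whose structure groups are these modules. The orthogonal complements of the fibers are $G$-invariant connections. The sequence ends at $Y/N=L/C$, where $L=G/N$, and $G$ acts on the modules through $L$.

The Lie algebra of $L$ is $\fr a\oplus\fr s$, with $\fr a$ central and $\fr s$ semisimple. Choose a $C$-invariant Cartan decomposition $\fr s=\fr u\oplus\fr p$, and let $U\le L$ be its stabilizer. Then $L/U$ is a symmetric space of noncompact type or a point, so $U/C$ is contractible. The Lie algebra $\fr a\oplus\fr u$ of $U$ is of compact type. Hence $U^0$ is the product of a compact group and a vector group, and the compact factor must be $C^0$.

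The vector group $U^0/C^0$ acts on $L/C=L^0/C^0$ from the right. Let $E_1\le U^0/C^0$ be the image of $\fr u$, and let $C'$ be the closed subgroup generated by $C$ and $\exp\fr u$. Then $L/C\to X:=L/C'$ is a principal $E_1$-bundle. The group $L$ normalizes the $E_1$-action, and acts on $E_1$ through the finite group $L/L^0$.

The Lie algebra of $C'$ is $\fr a_0\oplus\fr u$ for some $\fr a_0\le\fr a$. Let $\fr a_1$ be a $C$-invariant complement of $\fr a_0$ in $\fr a$. The $C'$-invariant subspace $\fr a_1\oplus\fr p$ defines an invariant connection on $L/C\to X$. It also makes $X$ a symmetric space, isometric to the product of a Euclidean space and $L/U$. The geodesics through the base point are the curves $\exp(t\xi)C'$ with $\xi\in\fr a_1\oplus\fr p$.

It remains to find an equivariant totally geodesic map $X\to\mathcal P(W)$ for each irreducible real representation $\rho\colon L\to GL(W)$. By Clifford's theorem $\fr a$ acts semisimply. So for $a\in\fr a$ we have $\rho(a)=\alpha(a)+\beta(a)$, where $\alpha(a)$, $\beta(a)$ are semisimple, commute with $\rho(L^0)$, and have real and imaginary eigenvalues, respectively. The real Lie algebra
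\[
\rho(\fr u)+i\rho(\fr p)+i\alpha(\fr a)+\beta(\fr a)
\]
generates a relatively compact subgroup of $GL(W\otimes\mathbb C)$ that is normalized by $\rho(C)$. Take a Hermitian inner product invariant under this subgroup and under $\rho(C)$, and let $q$ be its real part on $W$. Then $C'$ preserves $q$, the elements of $\beta(\fr a)$ are skew, and those of $\alpha(\fr a)+\rho(\fr p)$ are symmetric. Hence the equivariant map $lC'\mapsto\rho(l)\cdot q$ takes each curve $\exp(t\xi)C'$ to a geodesic, as required.

We have built a tower for $\pi_1(B)\le G$. So $B\in\mathcal T$ unless $Y=X$. In that case $B$ has a locally symmetric metric of $K\le0$, which either is of noncompact type or has a local Euclidean factor. In the latter case Proposition~\ref{prop:closed} applies.
\end{proof}

\section{Graph manifolds}\label{sec:graph}

Let $\overline B$ be a compact manifold, possibly disconnected, each of whose components has nonempty boundary. Put $S=\partial\overline B$. Assume that the interior of each component has a complete metric $g_H+g_F$ locally isometric to $\mathbf H^k\times\R^l$. Here $k\ge2$ and $l\ge1$ may depend on the component, and $g_H$, $g_F$ are the semidefinite forms coming from the two factors. Assume also that the interior has a neighborhood of infinity $(-\infty,0]\times S$ on which
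\[
g_H=d\tau^2+e^{2\tau}\kk,\qquad g_F=\ff_0,
\]
where $\kk+\ff_0$ is a flat metric on $S$ and the forms $\kk$, $\ff_0$ are parallel. The distribution $F=\ker\kk$ is tangent to the Euclidean factor.

A \emph{graph manifold} is the closed manifold $B$ obtained by gluing $S$ to itself by a fixed point free affine involution $\sigma$. It is \emph{irreducible} if $F\cap F'=0$, where $F'=\sigma_*F$. We allow $\sigma$ to preserve components of $S$, which gives one-sided hypersurfaces in $B$. The definition includes the irreducible graph manifolds of~\cite{FLS} that have no purely hyperbolic piece.

\begin{thm}\label{thm:graph}
Every irreducible graph manifold satisfies \textup{(ii)}.
\end{thm}

\begin{proof}
We construct a metric as in Lemma~\ref{lem:convex}. Fix a $\sigma$-invariant parallel metric on $S$, and let $F''$ be the orthogonal complement of $F\oplus F'$. Define three parallel forms on $S$:
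\begin{itemize}
\item $\ff$ equals $\ff_0$ on $F$ and has kernel $F'\oplus F''$;
\item $\ff'=\sigma^*\ff$;
\item $\ff''$ equals the fixed metric on $F''$ and has kernel $F\oplus F'$.
\end{itemize}
Choose smooth positive convex functions $p,u$ on $\R$ with $p',u'>0$ such that
\[
p(s)=u(s)=s\ \text{ for } s\ge1,\qquad p(s)=e^s,\ \ u(s)=e^{2s}\ \text{ for } s\ll0.
\]
A small constant $\e>0$ will be chosen last.

\emph{Step 1. The junction.} On the $(s,s')$-plane put
\[
\psi=\sqrt{1+p(s)^2+p(s')^2},\qquad g_0=ds^2+ds'^2-d\psi^2.
\]
Let $\partial f$ and $\partial^2f$ denote the Euclidean gradient and Hessian. Since $p'\le1$, the function $w=1-|\partial\psi|^2$ is at least $\psi^{-2}$, so $g_0$ is Riemannian. Both partial derivatives of $\psi$ are positive. Also $\partial^2\psi$ is positive definite, because $\sqrt{1+a^2+b^2}$ has positive definite Hessian and is increasing in $a,b>0$. The Christoffel symbols of $g_0$ are $-\psi_k\psi_{ij}/w$, and therefore
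\begin{gather*}
K_{g_0}=-\frac{\det\partial^2\psi}{w^2},\qquad
\Hess f=\partial^2f+\frac{\partial f\cdot\partial\psi}{w}\,\partial^2\psi,\\
\langle\nabla f_1,\nabla f_2\rangle=\partial f_1\cdot\partial f_2+\frac{(\partial f_1\cdot\partial\psi)(\partial f_2\cdot\partial\psi)}{w}.
\end{gather*}
On $\R^2\times S$ consider the metric
\begin{equation}\label{eq:junction}
g_0+\e^2\big(u(s)^2\,\ff+u(s')^2\,\ff'+\psi^2\,\ff''\big).
\end{equation}
It is invariant under the free involution $\hat\sigma(s,s',y)=(s',s,\sigma y)$. Locally it is a warped product with flat fibers. Each of the three warping functions $f$ satisfies $\partial^2 f\ge0$, has nonnegative partial derivatives, and has $\partial f\cdot\partial\psi>0$. So all the quantities~\eqref{eq:warp} are negative. On a region where $s,s'$ are bounded above, $\psi$, $\partial f/f$ and $\partial^2f/f$ are bounded, so the curvature is bounded. Such a region has finite volume, because $F$ and $F'$ have positive rank.

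\emph{Step 2. A convex domain.} For $s,s'\ge1$ the metric $g_0$ is that of the hyperboloid model $\psi^2=1+s^2+s'^2$ of $\mathbf H^2$. In the Klein coordinates $(s/\psi,s'/\psi)$, the sets $|s|\le2$ and $|s'|\le2$ are bounded by ellipses that touch the unit circle at $(0,\pm1)$ and $(\pm1,0)$, respectively. Their support functions are
\[
\sqrt{1-\tfrac15\cos^2\omega},\qquad\sqrt{1-\tfrac15\sin^2\omega}.
\]
Let $\eta(\omega)$ be a symmetric regularized maximum of these two functions. We take it to differ from the maximum only near the directions where they coincide, and to stay below $1$ there. Then $\eta+\eta''>0$. So $\eta$ is the support function of a positively curved oval that encloses both ellipses, agrees with them near the four points of tangency, and otherwise lies in the open disk.

Let $D\subset\R^2$ be the union of $\{\min(s,s')\le2\}$ and the part of $\{s,s'\ge1\}$ enclosed by the oval. Then $D$ is symmetric in $s,s'$, and differs from $\{\min(s,s')\le2\}$ by a bounded set. Its boundary is a smooth curve in $\{s,s'\ge2\}$. This curve has positive geodesic curvature, since geodesics of the Klein model are straight lines.

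In the coordinates $(s,s',\psi)$, the outward normal of $\partial D$ is a positive multiple of $(\cos\omega,\sin\omega,\eta(\omega))$ for some $\omega\in(0,\pi/2)$. So all three warping functions have positive outward derivative. Hence $D\times S$ has strictly convex boundary in the metric~\eqref{eq:junction}.

Put $h(s)=\sqrt{1+p(s)^2}$, and define $t$ by $s'=h(s)\sinh t$. Fix $t_0$ so large that the part of $D$ with $t\ge t_0$ and $s'>2$ is $\{s\le2,\ t\ge t_0\}$ and lies in $\{s'>2\}$. We call this part the \emph{arm}. On the arm $\psi=h\cosh t$ and $ds'^2-d\psi^2=h^2dt^2-dh^2$, so~\eqref{eq:junction} becomes
\begin{equation}\label{eq:arm}
(1-h'^2)\,ds^2+h^2\big(dt^2+\e^2(\sinh^2t\;\ff'+\cosh^2t\;\ff'')\big)+\e^2u(s)^2\,\ff.
\end{equation}

\emph{Step 3. The pieces.} We modify $g_F$ and $g_H$ on $(-\infty,0]\times S$. Let $T\colon\ker\ff_0\to F$ be the parallel linear map whose graph is $F'\oplus F''$. Let $\chi(\tau)$ equal $1$ for $\tau\le-2$ and $0$ for $\tau\ge-1$. Redefine $g_F$ to be the form that equals $\ff_0$ on $F$ and whose kernel is spanned by $\partial_\tau$ and the graph of $\chi(\tau)T$. Thus $g_F=\ff$ for $\tau\le-2$.

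Next choose a family $\kk_t$, $t\ge t_0$, of parallel semidefinite forms on $S$ with kernel $F$ such that
\[
\kk_t=\sinh^2t\;\ff'+\cosh^2t\;\ff''\ \text{ for } t\le t_0+1,\qquad \kk_t=e^{2t}\kk\ \text{ for } t\ge t_1.
\]
We take $t_0$ and $t_1-t_0$ large and interpolate $e^{-2t}\kk_t$ linearly with a slowly varying cutoff. Then on $TS/F$ the operator $A=\frac12\kk_t^{-1}\partial_t\kk_t$ is close to the identity, and $\partial_tA$ is close to $0$. The curvature of $dt^2+\e^2\kk_t$ transverse to $F$ is given by $-\partial_tA-A^2$ and $-A\wedge A$. It is therefore at most $-\frac12$, independently of $\e$.

Let $\e$ be so small that $t_1+\log\e<-2$, and put $t=\tau-\log\e$. Remove the set $\{t<t_0\}$ from the interior of $\overline B$, which leaves a copy $B_0$ of $\overline B$. For $t\le t_1$ redefine $g_H$ to be $dt^2+\e^2\kk_t$. On $(-\infty,2]\times B_0$ consider the metric
\begin{equation}\label{eq:piece}
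dx^2+h(s)^2g_H+\e^2u(s)^2g_F,\qquad\text{where } dx=\sqrt{1-h'^2}\,ds.
\end{equation}
It agrees with~\eqref{eq:arm} for $t_0\le t\le t_0+1$. It has finite volume, and the hypersurface $s=2$ is strictly convex because $h',u'>0$.

\emph{Step 4. Curvature on the pieces.} Since $0<h'<1$ and $h''>0$, the derivatives $h_x,h_{xx},u_x,u_{xx}$ are positive. As $s\to-\infty$ we have $h\to1$, and each of these four derivatives is comparable to $e^{2s}=u$.

Outside the zone $-2\le\tau\le-1$, the metric~\eqref{eq:piece} is locally a doubly warped product over a line. The quantities~\eqref{eq:warp} are
\[
-\frac{h_{xx}}h,\quad-\frac{u_{xx}}u,\quad-\frac{h_xu_x}{hu},\quad-\frac{u_x^2}{u^2},\quad\frac{K_{g_H}-h_x^2}{h^2}.
\]
They are bounded, and each is at most $-cu$ for a constant $c>0$ independent of $\e$.

In the zone $-2\le\tau\le-1$, the same estimate holds for the metric obtained by setting $\chi=0$. To compare the two metrics, take local parallel orthonormal frames $\{Y_j\}$ of $\ker\ff_0$ and $\{Z_a\}$ of $F$. Then
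\[
\partial_x,\qquad h^{-1}\partial_\tau,\qquad h^{-1}e^{-\tau}(Y_j+\chi TY_j),\qquad(\e u)^{-1}Z_a
\]
is an orthonormal frame for~\eqref{eq:piece}. Its structure functions depend only on $(x,\tau)$. They coincide with those for $\chi=0$, except that the bracket of the second and third fields has the extra term $h^{-2}e^{-\tau}\chi'\,TY_j$. The coefficients of this term in the frame are $O(\e u)$, and so are their frame derivatives. The other structure functions and their frame derivatives are bounded independently of $\e$. By comparison of frames, the curvature is bounded and $K\le-cu+O(\e u)$. We now fix $\e$ so small that this is negative.

\emph{Step 5. Assembly.} Let $D_0$ be obtained from $D$ by deleting the part of the arm where $t>t_0+1$, together with its mirror image. On $D_0$ both coordinates are bounded above. Glue $(D_0\times S)/\hat\sigma$ to $(-\infty,2]\times B_0$ along their common part $\{s\le2,\ t_0\le t\le t_0+1\}\times S$.

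The set $D_0\cap\{s'\ge s\}$ is a half-strip bounded by the ray $t=t_0+1$, an arc of $\partial D$, and a ray of the diagonal. Over the diagonal, $\hat\sigma$ acts as $\sigma$. So the glued manifold is diffeomorphic to $(-\infty,0]\times B$. Its metric is complete, because $h'$ is bounded away from $1$ for $s\le2$, and $g_0\ge\psi^{-2}(ds^2+ds'^2)$. It has finite volume, bounded negative curvature, and strictly convex boundary. Lemma~\ref{lem:convex} completes the proof.
\end{proof}

\section{Surface bundles over tori}

In this section we prove Theorem~\ref{thm:no}. Let $\Sigma$ be a closed orientable surface of genus two, cut by a simple closed curve $c$ into one-holed tori $\Sigma_1$, $\Sigma_2$. Let $M$ be the mapping torus of the Dehn twist about $c$. It is the union of $\Sigma_1\times S^1$ and $\Sigma_2\times S^1$. For a suitable orientation of $c$, the fibers $f_1,f_2\in\pi_1(M)$ of these pieces satisfy $f_2=f_1c$. The element $f_i$ centralizes $\pi_1(\Sigma_i)$, in which $c$ is a commutator.

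For an isometry $\gamma$ of a Hadamard manifold put $d_\gamma(x)=d(x,\gamma x)$. Recall that $\ell(\gamma):=\inf d_\gamma$ equals $\lim d(x,\gamma^jx)/j$. The following lemma adapts an argument of Kapovich and Leeb~\cite{KL} to actions that need not be semisimple.

\begin{lem}\label{lem:twist}
If $\pi_1(M)$ acts isometrically on a Hadamard manifold, then $\ell(c)=0$.
\end{lem}

\begin{proof}
We first show that $\ell(f_1f_2)\ge2\ell(f_i)$, for which we may assume $\ell(f_i)>0$. By~\cite{KM} there is a unit speed ray $\alpha$ with $d(f_i^jx,\alpha(j\ell(f_i)))=o(j)$. Its endpoint is fixed by the centralizer of $f_i$. The amount by which an element shifts the Busemann function of $\alpha$ is a homomorphism $\beta$ from the centralizer to $\R$, with $|\beta|\le\ell$ and $|\beta(f_i)|=\ell(f_i)$. Since $\beta(c)=0$ and $f_1f_2=f_i^2c^{\pm1}$, the claim follows.

In nonpositive curvature, the sum of the squared diagonals of a quadrilateral is at most the sum of its squared sides. Apply this to $x$, $f_1^jx$, $f_1^jf_2^jx$, $f_2^jx$, divide by $j^2$, and let $j\to\infty$. This gives
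\[
\ell(f_1f_2)^2+\ell(c)^2\le2\ell(f_1)^2+2\ell(f_2)^2\le\ell(f_1f_2)^2.\qedhere
\]
\end{proof}

Now let $V$ be a complete manifold with $-1\le K<0$. Let $W\subset V$ be a closed codimension zero submanifold of finite volume, diffeomorphic to $[0,\infty)\times B$ with $B$ closed and connected. Let $H$ be the image of $\pi_1(W)$ in $\pi_1(V)$. The next lemma is essentially contained in~\cite{BP}.

\begin{lem}\label{lem:horo}
The group $H$ is nontrivial. If its center is nontrivial, then $\pi_1(B)\to H$ is an isomorphism, and $H$ preserves a Busemann function on $\widetilde V$ and acts cocompactly on its level sets.
\end{lem}

\begin{proof}
Since $K\le0$ and $W$ has finite volume, the injectivity radius tends to zero along $W$. So $H$ contains nontrivial elements with arbitrarily small $\ell$.

Let $z\ne1$ be central in $H$. If $z$ had an axis, it would be unique because $K<0$. Then $H$ would act on the axis as a discrete group of translations, and $\ell$ would be bounded away from zero on $H\smallsetminus\{1\}$. Hence the $H$-invariant convex function $d_z$ does not attain its infimum. By~\cite[\S3.9]{BGS}, $H$ then preserves a Busemann function $b$.

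The gradient flow of $b$ identifies $\widetilde V/H$ with $\R\times P$, where $P$ is the quotient of a horosphere. The flow does not decrease volume, so $\widetilde V/H$ has infinite volume. Now $W$ lifts to a closed noncompact subset of $\widetilde V/H$ of finite volume with compact frontier. Therefore $\R\times P$ has at least two topological ends. Thus $P$ is compact, and $W$ contains the product of $P$ with a ray, which in turn contains a subcollar of $W$. Any loop in $W$ can be pushed into that subcollar. If it is trivial in $H$, then it contracts in the product of $P$ with the ray, and hence in $W$.
\end{proof}

\begin{prop}\label{prop:center}
Suppose that $\pi_1(B)$ contains $\pi_1(M)$, and that the subgroup $\pi_1(\Sigma)$ is normal in $\pi_1(B)$. Then $H$ has trivial center.
\end{prop}

\begin{proof}
Otherwise Lemma~\ref{lem:horo} gives $H=\pi_1(B)$ and an invariant Busemann function $b$, centered at a point $\xi$. Choose a compact subset of $\{b=0\}$ whose translates cover $\{b=0\}$, and let $\Omega$ be the union of the rays from this subset to $\xi$. Then $H\Omega=\{b\le0\}$. For each $\gamma\in H$ the function $d_\gamma$ is nonincreasing along rays to $\xi$, and so is bounded on $\Omega$.

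Fix $\gamma\in\pi_1(\Sigma)$ that is nonzero in $H_1(\Sigma)$, and let $d_\gamma\le d_0$ on $\Omega$. Let $\mu\le1$ be a Margulis constant for $-1\le K\le0$ in the dimension of $V$, see~\cite{BGS}. By volume comparison there is $J$ such that, among any $J+1$ points in a ball of radius $d_0+1$ in $\widetilde V$, some two are at distance less than $\mu$.

By Lemma~\ref{lem:twist}, $d_c<\mu/J$ at some point. Move this point toward $\xi$ until $b\le 0$, and then translate it into $\Omega$. We obtain $y\in\Omega$ and a conjugate $c_1$ of $c$ with $d_{c_1}(y)<\mu/J$. The points $c_1^j\gamma^{-1}y$, $0\le j\le J$, lie within $d_0+1$ of $y$. Hence $c_1^m$ moves $\gamma^{-1}y$ by less than $\mu$ for some $1\le m\le J$. Thus both $c_1^m$ and $\gamma c_1^m\gamma^{-1}$ move $y$ by less than $\mu$, and by the Margulis lemma they generate a virtually nilpotent group.

This group lies in $\pi_1(\Sigma)$, so it is cyclic. Viewing $\pi_1(\Sigma)$ as a Fuchsian group, we see that $\gamma$ preserves the axis of $c_1$. So a nonzero power of $\gamma$ is a power of $c_1$. But $c_1$ is the image of $c$ under an automorphism of $\pi_1(\Sigma)$, and hence vanishes in the torsion-free group $H_1(\Sigma)$. This contradicts the choice of $\gamma$.
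\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:no}}]
(1) The hyperelliptic involution $\iota$ of $\Sigma$ can be chosen to act as a rotation on an annulus around $c$, and then it commutes with the Dehn twist. Let $B_4$ be the $\Sigma$-bundle over $T^2$ with these two monodromies, and put $B=B_4\times T^{n-4}$. This manifold is aspherical. It is double covered by $M\times T^{n-3}$, so its simplicial volume is zero. The manifold $B_4$ is orientable, and has zero signature because $M\times S^1$ does. So $B_4$ bounds, and hence so does $B$.

The manifold $B$ fibers over $T^{n-3}$, and the fiber is the mapping torus $M_\iota$ of $\iota$. The regular Seifert fiber of $M_\iota$ represents a central element $z$ of $\pi_1(B)$. The group $\pi_1(M_\iota)/\langle z\rangle$ is the orbifold fundamental group of $\Sigma/\iota$, a sphere with six cone points, so it is generated by torsion elements.

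Suppose that $B$ is an end. Then $H$ is a nontrivial torsion-free quotient of $\pi_1(B)$. If $z$ survives in $H$, then $H$ has nontrivial center. If not, then all of $\pi_1(M_\iota)$ dies in $H$, so $H$ is abelian. Both cases contradict Proposition~\ref{prop:center}.

(2) If $B=M\times T^k$ satisfied (ii), we could rescale the metric on $V=\R\times B$ and apply Proposition~\ref{prop:center}. This is impossible, since $H=\pi_1(B)$ has nontrivial center.

Suppose that $B$ is an end of $V$, so that $\dim V=k+4$. By Proposition~\ref{prop:center}, $\pi_1(T^k)$ maps trivially to $\pi_1(V)$. So a component of the preimage of the collar $W$ in $\widetilde V$ is the product of $T^k$ with another manifold. The torus $T^k$ is homologically nontrivial in this component, and can be pushed arbitrarily far along the collar. On the other hand, by~\cite[Corollary 3]{AP} the preimage in $\widetilde V$ of a sufficiently thin part of $V$ has no homology in degrees $\ge\lfloor(k+4)/2\rfloor$. For $k\ge3$ this is a contradiction.
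\end{proof}

\section{Proofs of Theorems~\ref{thm:main}, \ref{thm:three} and Corollary~\ref{cor:hom}}

Theorem~\ref{thm:main} is the combination of Propositions~\ref{prop:closed} and~\ref{prop:hom} with Theorems~\ref{thm:tower} and~\ref{thm:graph}.

\begin{proof}[Proof of Theorem~\textup{\ref{thm:three}}]
Necessity follows from~\cite{Gro82} and~\cite{AP}. Every closed $3$-manifold bounds and satisfies (i), and (ii) passes to disjoint unions. So by Theorem~\ref{thm:ont} it suffices to verify (ii) for a connected aspherical $B$ of zero simplicial volume.

We use geometrization~\cite{MT} in the following form; see~\cite{Sco, Bon}, which include the nonorientable case. Either $B$ is geometric, or it can be cut along disjoint incompressible tori and Klein bottles, one-sided or two-sided, into pieces with complete finite volume metrics modelled on $\mathbf H^3$ or $\mathbf H^2\times\R$. Moreover, the Seifert fibrations of the pieces do not extend, even up to isotopy, across any of the cutting surfaces. Since the simplicial volume vanishes, the geometry $\mathbf H^3$ occurs in neither case~\cite{Som}.

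If $B$ is geometric, then it lies in $\mathcal T$ by Proposition~\ref{prop:hom}. Otherwise the union $\overline B$ of the pieces is as in Section~\ref{sec:graph}, with $k=2$ and $l=1$, and $B$ is obtained from it by a free involution $\sigma$ of $S=\partial\overline B$. Pull back a flat metric from $S/\sigma$ to $S$. The identity map between the two flat structures on $S$ is homotopic, and hence isotopic, to an affine diffeomorphism. So we may assume that $\sigma$ is affine. If the line fields $F$ and $F'$ agreed on a component of $S$, the Seifert fibrations would extend across its image in $B$. Thus $B$ is an irreducible graph manifold. In both cases Theorem~\ref{thm:main} gives (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{cor:hom}}]
Necessity is again due to Gromov. Closed locally symmetric manifolds of noncompact type have positive simplicial volume~\cite{LS, Buc}. So if $B$ has zero simplicial volume, it satisfies (ii) by Theorem~\ref{thm:main}. Its fundamental group is a torsion-free cocompact lattice in a Lie group with finitely many components, and hence has trivial Whitehead group~\cite{BFL}. The s-cobordism theorem gives (i), and Theorem~\ref{thm:ont} applies to $B\sqcup B$.
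\end{proof}

\end{document}
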